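\documentclass[11pt, reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem*{problem}{Model Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\KL}{\operatorname{KL}}

\title[The $k$-tuples conjecture at the scale of the mean gap]{The $k$-tuples conjecture for sums of two squares and other norms at the scale of the mean gap}
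\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Hardy--Littlewood asymptotic for the number of $n\leq x$ such that $n+h_1,\ldots,n+h_k$ are all sums of two squares, for almost all shifts $h_i\leq H$. Here $k$ is arbitrary, and $H$ may be any small constant times the mean gap $\sqrt{\log x}$. The same holds, with the appropriate mean gap, for the norms of ideals in any number field and for a general class of multiplicative sets. It follows that the sparse sets in this class have Poisson spacing statistics. The proof rests on a transference principle that uses only an upper bound sieve and multiplicativity.
\end{abstract}

\maketitle

\section{Introduction}

Call a set $\cN\subseteq\mathbb{N}$ {\it multiplicative} if its indicator function is multiplicative, and write
$$\beta=\beta(x)=\frac{\#\{n\leq x:n\in\cN\}}{x}.$$
The basic example is the set $\cS$ of sums of two squares, for which $\beta\sim0.764\ldots/\sqrt{\log x}$. The analogue for $\cS$ of the prime $k$-tuples conjecture was formulated by Connors and Keating \cite{CK} for pairs, and by Freiberg, Kurlberg and Rosenzweig \cite{FKR} in general.

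\begin{conj}\label{conj}
Let $h=(h_1,\ldots,h_k)$ be a tuple of distinct integers, and let $\fS(h)$ be the associated product of local densities. Then
$$\#\{n\leq x:n+h_1,\ldots,n+h_k\in\cS\}=(\fS(h)+o(1))\beta^kx.$$
\end{conj}

Hooley \cite{Hoo} showed that this count is unbounded when $k\leq3$. For longer tuples, McGrath \cite{McG} proved that every admissible sequence of multiples of $4$ has an infinite subsequence whose initial segments all have infinitely many translates in $\cS$. Tao and Ziegler \cite{TZ} obtained the corresponding statement for primes. Both arguments use the Maynard--Tao sieve, which does not give the order of magnitude of the count. Recent work \cite{OAI,Wal} treats correlations of multiplicative functions at a fixed shift, but only for two factors.

It is therefore natural to ask for the asymptotic for almost all shifts $h_i\leq H$. For bounded multiplicative functions the averaged Elliott conjecture of Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT} is of this kind, but its error term exceeds the main term for a set as sparse as $\cS$. Higher correlations of divisor functions are known on average for $H\geq x^{\epsilon}$ \cite{MRSTT}. Lichtman and Ter\"av\"ainen \cite{LT} handle sparse factors in the presence of a M\"obius factor, with $H$ a power of $\log x$ that grows with the number of sparse factors. The local statistics of $\cS$, however, are governed by tuples whose length is the mean gap $1/\beta$. We reach this scale for every $k$.

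\begin{theorem}\label{theo:S}
Fix $k\geq1$ and $c>0$. Uniformly for $c\sqrt{\log x}\leq H\leq x^{1/20}$ we have
$$\sum_{\substack{h_1,\ldots,h_k\leq H\\ \text{distinct}}}\Big|\#\{n\leq x:n+h_1,\ldots,n+h_k\in\cS\}-\fS(h)\beta^kx\Big|=o(H^k\beta^kx).$$
\end{theorem}

We use nothing special to quadratic forms. Call a multiplicative set $\cN$ {\it regular} if the following two conditions hold.
\begin{enumerate}[label=(R\arabic*)]
\item There is $\alpha>0$ such that, for all $2\leq w\leq z$,
$$\sum_{\substack{w<p\leq z\\p\in\cN}}\frac1p\geq\alpha\sum_{w<p\leq z}\frac1p-O\Big(\frac1{\log w}\Big).$$
\item Every primitive Dirichlet character $\chi$ with $\sum_{p\in\cN}(1-\operatorname{Re}\chi(p))/p<\infty$ equals $1$ on the elements of $\cN$ coprime to its conductor.
\end{enumerate}
The norms of the ideals of any number field form a regular set. For a regular set and $q\mid Q$ we define
$$\varpi_q(a)=\lim_{x\to\infty}\frac{q\,\#\{n\leq x:n\in\cN,\ n\equiv a\ (\text{mod } q)\}}{\beta x},$$
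$$\fS_Q(h;b,q)=\frac qQ\sum_{\substack{a\ (\text{mod } Q)\\a\equiv b\ (\text{mod } q)}}\prod_{i=1}^k\varpi_Q(a+h_i),\qquad\fS(h;b,q)=\lim_{w\to\infty}\fS_{w!}(h;b,q).$$
These limits exist (see Section~\ref{sec:prelim}). We omit $b,q$ from the notation when $q=1$. Our main result is the following.

\begin{theorem}\label{theo:main}
Let $\cN$ be a regular multiplicative set. Fix $k,q\geq1$, $b\in\Z$ and $c>0$. If $x,H\to\infty$ with $c/\beta\leq H\leq x^{1/20}$, then
$$\sum_{\substack{h_1,\ldots,h_k\leq H\\ \text{distinct}}}\bigg|\sum_{\substack{n\leq x\\n\equiv b\ (\mathrm{mod}\ q)}}\prod_{i=1}^k1_{\cN}(n+h_i)-\fS(h;b,q)\frac{\beta^kx}{q}\bigg|=o(H^k\beta^kx).$$
\end{theorem}

Even without the absolute values, this determines the local statistics of $\cN$.

\begin{theorem}\label{theo:Poisson}
Let $\cN=\{s_1<s_2<\ldots\}$ be a regular multiplicative set with $\beta\to0$. Fix $k,q\geq1$, real numbers $t_1,\ldots,t_k>0$ and integers $a_0,\ldots,a_k$. The proportion of $s_i\leq x$ such that
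$$\beta(s_{i+j}-s_{i+j-1})\leq t_j\quad(1\leq j\leq k),\qquad s_{i+j}\equiv a_j\ (\mathrm{mod}\ q)\quad(0\leq j\leq k)$$
tends to $\prod_{j=1}^k(1-e^{-t_j})\prod_{j=0}^k(\varpi_q(a_j)/q)$.
\end{theorem}

Matom\"aki and Radziwi\l\l\ \cite{MR} showed that multiplicative sets satisfying (R1) have the expected number of elements in almost all intervals much longer than the mean gap. Their theorem is one of our inputs. At the mean gap itself, Poisson laws were derived from $k$-tuples hypotheses in \cite{FKR} for $\cS$, and in \cite{Hei} for binary quadratic forms. The statement about residue classes gives the main term predicted for $\cS$ in \cite{DDNS}. Kimmel and Kuperberg \cite{KK}, building on McGrath's sieve, had obtained positive density for patterns made of two constant blocks.

\begin{remark}
We do not prove Conjecture~\ref{conj} for any individual tuple with $k\geq2$, and we obtain no rate of convergence. Since $c$ is arbitrary, our results also hold when $\beta H\to0$ sufficiently slowly.
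\end{remark}

\section{Outline of new ideas}

Put $f=1_{\cN}/\beta$. This function has mean $1$, but is in general unbounded.

\subsection{A model problem}
Most of the work goes into the following question, which asks for a dense model in the spirit of \cite{GT}.

\begin{problem}
Is there a bounded random function $\bg$ on $\{1,\ldots,H\}$ such that $\E\prod_i\bg(h_i)$ is close to the average of $\prod_if(n+h_i)$ over $n\leq x$, for almost all $h$?
\end{problem}

The usual Cauchy--Schwarz arguments fail here, because an interval of length $H$ typically contains only $O(1)$ elements of $\cN$.

\subsection{Using each integer many times}
As in Tao's work \cite{Tao}, we multiply the pattern $n+h_i$ by a number $d\in\cN$. Letting $d$ vary near $N$, we obtain many patterns inside one window of length about $NH$. An integer with many divisors $d$ takes part in many of these patterns. Graphs of this kind are studied in \cite{HR,Pil}. Passing to integers with unusually many prime factors, to make the degree a large power of $\log N$, is also a feature of recent two-point arguments (see \cite{Wal} and the references there).

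\subsection{Conditioning on a random sample}
The sieve bounds a $K$-point correlation of $f$ by $K^{O(K)}$. Hence the elements of $\cN$ in the window differ from a random set by only $O(\log N)$ bits of entropy each. We reveal a random sample of them. Afterwards, a typical remaining point has total dependence $O(\log N)$ on the others, so it is nearly independent of the other points in most of its patterns. This is a version for point processes of the pinning lemma of Montanari \cite{Mon} and Raghavendra--Tan \cite{RT}; see also \cite{Eld}.

\subsection{Ruling out rigidity}
Conditional independence is useless if the sample predicts the remaining points, as it would for a lattice. We show that the sample cannot even predict one small prime factor of $n+h_i$. If it could, the overlaps between patterns would let us reconstruct many points from very little information, contradicting the sieve bound. The counting resembles the container method \cite{BMS}.

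Once the model exists, Bessel's inequality lets us stretch $H$ by a large constant, and \cite{MR} applies. The treatment of irrational frequencies is related to the Daboussi--K\'atai argument \cite{Kat}.

\subsection{Outline of the paper}
Section~\ref{sec:deduce} derives Theorems~\ref{theo:S} and~\ref{theo:Poisson} from Theorem~\ref{theo:main}. Section~\ref{sec:prelim} lists three standard estimates, which are proved in the appendices. Section~\ref{sec:model} states our solution to the model problem and deduces Theorem~\ref{theo:main}. The solution occupies Sections~\ref{sec:tech} and~\ref{sec:proof}.

\section{Proofs of the applications}\label{sec:deduce}

\begin{proof}[Proof of (Theorem~\ref{theo:main} $\Rightarrow$ Theorem~\ref{theo:S})]
We check that the ideal norms of any number field form a regular set. This set is multiplicative and contains the completely split primes, so (R1) follows from Chebotarev's theorem. Given $\chi$, consider the ray class character $\mathfrak a\mapsto\chi(N\mathfrak a)$. If it is non-trivial, then it differs from $1$ on a positive proportion of the prime ideals of degree one, and the series in (R2) diverges. This proves (R2).

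The field $\mathbb Q(i)$ gives $\cS$, and Lemma~\ref{lem:sing} identifies the singular series.
\end{proof}

\begin{proof}[Proof of (Theorem~\ref{theo:main} $\Rightarrow$ Theorem~\ref{theo:Poisson})]
Choose $\mathbf n\leq x$ uniformly, and consider the points $(\beta(s-\mathbf n),s\bmod q)$ with $s\in\cN$, $s>\mathbf n$. Let $I_1,\ldots,I_k\subset(0,\infty)$ be bounded intervals. By Theorem~\ref{theo:main} and Lemma~\ref{lem:sing}, the expected number of $k$-tuples of distinct points in $\prod_i(I_i\times\{a_i\})$ may be computed with $\fS_Q$, up to an error that is small when $Q=w!$ is large. The mean of $\varpi_Q$ over a class $a\pmod q$ is $\varpi_q(a)$. So this expectation tends to $\prod_i|I_i|\varpi_q(a_i)/q$.

By the method of moments, the points converge to a unit Poisson process with independent marks of law $\varpi_q/q$. Now count the points in $(0,1]$ that begin the pattern in the theorem. This count is almost surely continuous for the limiting process, and it has bounded second moment. Its expectation therefore tends to the stated product. That expectation is the required proportion, up to $o(1)$.
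\end{proof}

\section{Notation}

The regular set $\cN$ is fixed, and all constants may depend on it. A prime is {\it good} if it lies in $\cN$, and {\it bad} otherwise. We write $[H]=\{1,\ldots,\lfloor H\rfloor\}$ and $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\Z$. Random objects are in boldface, and a subscript on $\E$ denotes an average. Unless stated otherwise, $H=H(x)$ satisfies
\begin{equation}\label{eq:range}
H\to\infty,\qquad\beta H\gg1,\qquad H\ll x^{1/20}.
\end{equation}
With $f=1_{\cN}/\beta$, put
$$\Gamma(h;b,q)=\E_{n\leq x,\ n\equiv b\ (\text{mod } q)}\prod_if(n+h_i).$$
All such correlations, and also $\fS(h;b,q)$, are defined to be $0$ when two shifts coincide.

\section{Preliminaries}\label{sec:prelim}

The dependence on $K$ in the first lemma is essential for us.

\begin{lemma}[Upper bound sieve]\label{lem:sieve}
Fix $K$ and $Q$, let $x$ be large, and let $I\subset[0,\infty)$ be an interval of length at least $\sqrt x$. For any $b$ and any distinct positive integers $h_1,\ldots,h_K$ we have
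$$\E_{n\in I,\ n\equiv b\ (\mathrm{mod}\ Q)}\prod_{i=1}^Kf(n+h_i)\leq(CK)^{2K}\prod_{i<j}\mathfrak s(h_i-h_j),\qquad\mathfrak s(h)=\prod_{\substack{p\mid h,\ p\nmid Q\\p>K^4}}\Big(1+\frac{3K}p\Big).$$
Suppose the $h_i$ range independently over prescribed classes modulo $Q$, inside a common interval whose length tends to infinity. Then the left side has mean square at most $(CK)^{4K}$. The constant $C$ depends only on $\cN$ and on the bad primes dividing $Q$.
\end{lemma}

\begin{lemma}[Short intervals]\label{lem:MR}
We have $\beta(tx)\sim\beta(x)$ for fixed $t>0$, and the limits $\varpi_q(a)$ exist. For fixed $a,q$,
$$\E_{n\leq x}\bigg|\frac1H\sum_{\substack{h\leq H\\n+h\equiv a\ (\mathrm{mod}\ q)}}f(n+h)-\frac{\varpi_q(a)}q\bigg|^2\to0$$
as $\min(x,\beta H)\to\infty$ with $H\leq x^{1/19}$.
\end{lemma}

\begin{lemma}[Singular series]\label{lem:sing}
The limit $\fS(h;b,q)$ exists for distinct $h_i$, and
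$$\lim_{w\to\infty}\limsup_{H\to\infty}\E_{h\in[H]^k}|\fS(h;b,q)-\fS_{w!}(h;b,q)|=0.$$
For $\cN=\cS$ and $q=1$ it is the singular series of \cite{FKR}.
\end{lemma}

\section{The dense model}\label{sec:model}

The following proposition answers the model problem.

\begin{prop}[Dense model]\label{prop:model}
Assume \eqref{eq:range}, and fix $k,q,b$ and $\epsilon>0$. There is a constant $M$ such that for every large $x$ there is a random function $\bg:[H]\to[0,M]$ with
$$\E_{h\in[H]^j}\Big|\Gamma(h;b,q)-\E\prod_{i=1}^j\bg(h_i)\Big|\leq\epsilon\qquad(1\leq j\leq k).$$
\end{prop}

In this section we deduce Theorem~\ref{theo:main}. We may take $H$ to be an integer. Fix a sequence of pairs $(x,H)$ satisfying \eqref{eq:range}, and a non-principal ultrafilter on it. All limits in this section are along the ultrafilter; it is enough to prove the theorem in this sense. Call a real sequence $\theta=\theta(x)$ {\it irrational} if $\lim H\|j\theta\|=\infty$ for every integer $j\geq1$.

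\subsection{Two-point correlations}
For fixed $L>0$ and a bounded function $F:\Z\to\mathbb C$, which may depend on $x$, put
$$R_L(F)=\lim\frac1{L^2xH}\sum_{\substack{n,n'\leq Lx\\n\neq n'}}F(n)\overline{F(n')}f(n)f(n')\Big(1-\frac{|n-n'|}{LH}\Big)_+.$$
Suppose $|F|\leq1$. Lemma~\ref{lem:sieve} gives
\begin{equation}\label{eq:cont}
R_L(F)\ll1,\qquad R_L(F)-R_{L'}(F)\ll|\log(L/L')|.
\end{equation}
Let $p$ be good, and put $U_p(n)=p1_{p\mid n}$. We have $f(pn)=f(n)$ unless $p\mid n$. Bounding the exceptional terms by Lemma~\ref{lem:sieve}, we obtain
\begin{equation}\label{eq:scale}
R_L(U_pF)=R_{L/p}(F(p\,\cdot))+O(1/p).
\end{equation}

\begin{lemma}[Bessel inequality]\label{lem:Bessel}
Let $\theta$ be irrational. Let $F_i(n)=\phi_i(n)e(j_i\theta n)$ be finitely many functions, with $j_i\in\Z$ and $\phi_i$ fixed of period $Q$. Suppose that the functions $\Phi_i(a,\tau)=\phi_i(a)e(j_i\tau)$ on the probability space $\Z/Q\Z\times\mathbb R/\Z$ are orthogonal and have $L^2$ norm at most $1$. Then $\sum_iR_L(F_i)\ll1$, with a constant depending only on $\cN$ and the bad primes dividing $Q$.

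Moreover, for each $j$, $R_L^{1/2}$ is a seminorm on the functions $\phi(n)e(j\theta n)$ with $\phi$ periodic.
\end{lemma}

\begin{proof}
By the first part of Lemma~\ref{lem:MR} we may replace $(x,H)$ by $(Lx,LH)$, and so take $L=1$. For Riemann integrable $\Phi,\Phi'$ put
$$\mathcal B(\Phi,\Phi')=\lim\E_{b\ (\text{mod } Q)}\E_{h,h'\in[H]}\Phi(b+h,\theta h)\overline{\Phi'(b+h',\theta h')}\,\Gamma(h,h';b,Q).$$
Then $\mathcal B(\Phi_i,\Phi_i)=R_1(F_i)$. By Proposition~\ref{prop:model}, $\mathcal B(\Phi,\Phi)$ is a limit of averages of $|\E_h\Phi(b+h,\theta h)\bg(h)|^2$. So $\mathcal B$ is positive semidefinite, which gives the last claim.

Lemma~\ref{lem:sieve} gives $\Gamma(h,h';b,Q)\ll\mathfrak s(h-h')$. The function $\mathfrak s$ has bounded mean, and its truncated products approximate it in mean. These have periods coprime to $Q$. Also $\theta h$ equidistributes in every fixed progression. Hence $|\mathcal B(\Phi,\Phi')|\ll\|\Phi\|_1\|\Phi'\|_1$.

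Partition $\Z/Q\Z\times\mathbb R/\Z$ into short arcs $E$. On the corresponding step functions, $\mathcal B$ has trace $\sum_E\mathcal B(1_E,1_E)/|E|\ll1$. By positivity and Bessel's inequality, this trace bounds $\sum_i\mathcal B(\Pi\Phi_i,\Pi\Phi_i)$, where $\Pi$ is the orthogonal projection onto the step functions. Now let the arcs shrink.
\end{proof}

\begin{lemma}\label{lem:two}
\begin{enumerate}[label=(\roman*)]
\item If $F$ is the indicator of $a\pmod q$, then $R_1(F)=(\varpi_q(a)/q)^2$.
\item If $F(n)=e(\xi n)$ with $\xi$ irrational, then $R_1(F)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $q=1$ in case (ii), and fix $0<\eta<1$. Apply Lemma~\ref{lem:Bessel} to finitely many of the functions $(U_p-1)F/\sqrt p$, with $p\nmid q$ good. It shows that $\sum_pR_L((U_p-1)F)/p$ converges. By the seminorm property and \eqref{eq:scale},
\begin{equation}\label{eq:down}
R_{L/p}(F(p\,\cdot))=R_L(F)+O(\eta)
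\end{equation}
for all good $p$ outside a set $\mathcal E_L$ with $\sum_{p\in\mathcal E_L}1/p<\infty$. Write $\nu(p)=\lfloor\eta^{-1}\log p\rfloor$.

(i) Let $L_0$ be large with $\eta^{-1}\log L_0\in\Z$, and let $s=\lceil2q/\alpha\rceil$. Consider the good primes outside $\bigcup_{0\leq i\leq s}\mathcal E_{L_0^i}$. We have $\sum_{\nu(p)=\nu}1/p\sim1/\nu$. So by (R1) there is a class modulo $q$ in which the values $\nu(p)$ of these primes form a set of upper logarithmic density at least $\alpha/q$. The translates of this set by $i\eta^{-1}\log L_0$, $0\leq i\leq s$, cannot be pairwise disjoint.

We thus find two of our primes with $p'\equiv p\pmod q$ and $p'/p=Le^{O(\eta)}$, where $L=L_0^i$ for some $1\leq i\leq s$. Since $F(p\,\cdot)=F(p'\,\cdot)$, \eqref{eq:cont} and \eqref{eq:down} give $R_1(F)=R_L(F)+O(\eta)$. By Lemma~\ref{lem:MR}, $R_L(F)\to(\varpi_q(a)/q)^2$ as $L\to\infty$, the omitted diagonal being $O(1/L)$. Let $L_0\to\infty$ and then $\eta\to0$.

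(ii) For each value $\nu$ taken by $\nu(p)$ on good primes outside $\mathcal E_1$, choose one such prime $p_\nu$. The remaining good primes $p>1/\eta$ outside $\mathcal E_1$ have divergent reciprocal sum. For finitely many of them put
$$F_p(n)=p^{-1/2}U_p(n)\,e(\xi np_{\nu(p)}/p).$$
The ratios $p_{\nu(p)}/p$ are distinct. So Lemma~\ref{lem:Bessel}, with $\theta=\xi/\prod p$, gives $\sum_pR_1(F_p)\ll1$. On the other hand, \eqref{eq:cont}--\eqref{eq:down} give $pR_1(F_p)=R_1(F)+O(\eta)$. Hence $R_1(F)\ll\eta$.
\end{proof}

\begin{lemma}\label{lem:cut}
For any functions $F=F_x:[H]\to[-1,1]$,
$$\lim\E_{h,h'\in[H]}F(h)F(h')\big(\Gamma(h,h')-\fS(h,h')\big)=0.$$
\end{lemma}

\begin{proof}
Up to a uniform $o(1)$, the bracket depends only on $h-h'$. For $|t|\leq H$ we have $1=2(1-|t|/2H)_+-(1-|t|/H)_+$. By Parseval's identity it therefore suffices to prove, for $H$ and for $2H$, that
\begin{equation}\label{eq:fourier}
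\lim\E_{h,h'\in[H]}e(\xi(h-h'))\big(\Gamma(h,h')-\fS(h,h')\big)=0
\end{equation}
for every sequence $\xi$. If $\xi$ is irrational, this follows from Lemmas~\ref{lem:two}(ii) and~\ref{lem:sing}.

Otherwise $\xi\equiv a/q+\tau/H\pmod1$, with $a,q$ fixed and $\tau$ convergent. Let $q\mid Q$. For $\Phi$ on $\Z/Q\Z\times[0,1]$ consider
$$\lim\E_b\E_{h,h'}\Phi(b+h,\tfrac hH)\overline{\Phi(b+h',\tfrac{h'}H)}\big(\Gamma(h,h';b,Q)-\varpi_Q(b+h)\varpi_Q(b+h')\big).$$
We have $\Gamma(h;b,Q)=\varpi_Q(b+h)+o(1)$. So Proposition~\ref{prop:model} exhibits this form as a limit of variances, and it is positive semidefinite. It vanishes when $\Phi$ is the indicator of a residue class times an interval $I$, by Lemma~\ref{lem:two}(i) with $|I|H$ in place of $H$. It therefore vanishes on all step functions, and by approximation on $\Phi(b,s)=e(ab/q+\tau s)$. This is \eqref{eq:fourier} with $\fS_Q$ in place of $\fS$, and Lemma~\ref{lem:sing} finishes the proof.
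\end{proof}

\subsection{Correlations of all orders}

\begin{proof}[Proof of (Proposition~\ref{prop:model} $\Rightarrow$ Theorem~\ref{theo:main})]
Put $\Delta(h)=\Gamma(h;b,q)-\fS(h;b,q)$ on $[H]^k$. We first show that
\begin{equation}\label{eq:cutk}
\lim\sup_{F_1,\ldots,F_k}\Big|\E_h\Delta(h)\prod_iF_i(h_i)\Big|=0,
\end{equation}
where the supremum is over functions $F_i:[H]\to[-1,1]$.

Given $\epsilon>0$, let $Q=w!$ be large, and choose $\mathbf a\pmod Q$ uniformly. Given $\mathbf a$, let $\bg$ be the model for this class, with accuracy $\epsilon$ up to order $2k$. Put
$$\bY_i=\E_hF_i(h)\bg(h),\qquad\bY_i'=\E_hF_i(h)\varpi_Q(\mathbf a+h).$$
Then $|\bY_i'|\leq1+o(1)$, and $\E\bY_i^{2k}\ll_k1$ by Lemma~\ref{lem:sieve}. Expanding the square and using Lemmas~\ref{lem:cut} and~\ref{lem:sing}, we get
$$\E(\bY_i-\bY_i')^2=\E_{h,h'}F_i(h)F_i(h')\big(\Gamma(h,h')-\fS_Q(h,h')\big)+O(\epsilon)\ll\epsilon.$$
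Hence $\E|\prod_i\bY_i-\prod_i\bY_i'|\ll_k\sqrt\epsilon$. Conditioning on $\mathbf a\equiv b\pmod q$ costs a factor $q$, and gives \eqref{eq:cutk}.

We finish by polynomial approximation, as in \cite{Gow}. Now let $\bg$ be the model for $b\pmod q$, and put $\Delta'(h)=\E\prod_i\bg(h_i)-\fS_Q(h;b,q)$. Then $\E_h|\Delta-\Delta'|\ll\epsilon$, and $|\Delta'|\leq M'$ with $M'$ independent of $x$. Choose a polynomial $P$ with $|P(y)|\leq1$ and $yP(y)\geq|y|-\epsilon$ on $[-M',M']$. Then
$$\E_h|\Delta|\leq\E_h\Delta P(\Delta')+O(\epsilon).$$
The function $P(\Delta')$ is a fixed linear combination of averages of products $\prod_iF_i(h_i)$ with bounded $F_i$. So the first term on the right tends to $0$ by \eqref{eq:cutk}.
\end{proof}

\section{Technical lemmas}\label{sec:tech}

\subsection{A pinning lemma}
Let $V$ be a finite set with weights $\pi(v)>0$ of total mass $m\geq2$. For $Z\subseteq V$ write $\pi^Z=\prod_{v\in Z}\pi(v)$ and $\pi(Z)=\sum_{v\in Z}\pi(v)$. Let $\bX\subseteq V$ be random. Form $\bT$ by keeping each point of $\bX$ independently with probability $t\in(0,1)$. Put
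$$G_t(Z)=\frac{\E\big[1_{Z\subseteq\bX}(1-t)^{|\bX\setminus Z|}\big]}{\pi^Z},\qquad\rho(U|Z)=\frac{G_t(Z+U)}{G_t(Z)}.$$
Here $+$ denotes union, with the convention that $G_t$ vanishes if a point is repeated. We only condition on sets $Z$ with $G_t(Z)>0$. Then $\P(\bT=Z)=t^{|Z|}\pi^ZG_t(Z)$, and directly from the definitions,
\begin{gather}
\P(U\subseteq\bX\setminus\bT\mid\bT=Z)=(1-t)^{|U|}\pi^U\rho(U|Z),\qquad\E\rho(U|\bT)=\frac{\P(U\subseteq\bX)}{\pi^U},\label{eq:I1}\\
t^{|U|}\pi^U\,\E\big[\rho(U|\bT)F(\bT+U)\big]=\E\big[1_{U\subseteq\bT}F(\bT)\big]\quad\text{for any }F.\label{eq:I2}
\end{gather}
Write $\KL(a,b)=a\log(a/b)-a+b$, so that $(a-b)^2\leq2(a+b)\KL(a,b)$.

\begin{lemma}[Pinning]\label{lem:pin}
Suppose that $\E|\bX|\ll m$ and
\begin{equation}\label{eq:L2}
\sum_{|Z|=K}\frac{\P(Z\subseteq\bX)^2}{\pi^Z}\leq m^{10K}\qquad(K\geq0).
\end{equation}
Then there is $t\in[1/4,1/2]$ such that
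\begin{align}
\sum_v\pi(v)\,\E\KL(\rho(v|\bT),1)&\ll m\log m,\label{eq:pin1}\\
\sum_{v,w}\pi(v)\pi(w)\,\E\big[\rho(w|\bT)\KL\big(\rho(v|\bT+w),\rho(v|\bT)\big)\big]&\ll m\log m.\label{eq:pin2}
\end{align}
\end{lemma}

\begin{proof}
We have $\partial_tG_t(Z)=-\sum_w\pi(w)G_t(Z+w)$. Differentiating $\P(\bT=Z)$ therefore gives, for any differentiable family $F_t$,
\begin{equation}\label{eq:gen}
\frac d{dt}\E F_t(\bT)=\E\Big[\partial_tF_t(\bT)+\sum_w\pi(w)\rho(w|\bT)\big(F_t(\bT+w)-F_t(\bT)\big)\Big].
\end{equation}
It also gives
$$\partial_t\rho(v|Z)=-\sum_w\pi(w)\rho(w|Z)\big(\rho(v|Z+w)-\rho(v|Z)\big).$$
Let $\Phi(t)\geq0$ be the left side of \eqref{eq:pin1}. These two formulas show that $\Phi'(t)$ is the left side of \eqref{eq:pin2}. In particular $\Phi$ is non-decreasing.

Taking $F_t=\log G_t$ in \eqref{eq:gen} gives $\int_0^t\Phi=\E\log G_t(\bT)+tm$. By \eqref{eq:L2} we have $\E[G_t(\bT)m^{-11|\bT|}]\leq2$. So Jensen's inequality gives $\E\log G_t(\bT)\leq O(m\log m)$. Hence $\Phi(1/2)\leq4\int_{1/2}^{3/4}\Phi\ll m\log m$. Finally, some $t\in[1/4,1/2]$ has $\Phi'(t)\leq4\Phi(1/2)$.
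\end{proof}

\subsection{A system of divisors}\label{sec:design}
Let $0<\epsilon<1/2$ and $B\geq20$. Let $S,r,C_1$ be large constants, let $u\geq1$ be an integer, and let $J$ be large in terms of all of these. Put
$$r_0=0,\qquad r_j=2^jr\quad(j\geq1),\qquad\ell=\exp(2r_{J+1}),\qquad\ell_j=\ell e^{-r_j}.$$
Thus $\ell_0=\ell$ and $\ell_{J+1}=\sqrt\ell$. For $0\leq j\leq J$, let $\cP_j$ be the set of good primes with $\ell_{j+1}<\log p\leq\ell_j$. Put $\cP=\bigcup_j\cP_j$ and $\lambda_j=\sum_{p\in\cP_j}1/p$. By (R1),
$$\alpha r\leq\lambda_0\leq4r,\qquad\alpha r_j/2\leq\lambda_j\leq2r_j\quad(j\geq1).$$
Let $\omega_j(n)$ count the primes of $\cP_j$ dividing $n$, and let $\kappa$ be the density of $\{n:\omega_0(n)=u\}$.

Put $s_0=1$ and $s_j=\lceil S\lambda_j\rceil$ for $j\geq1$. Let $\cD$ consist of the products of $s_j$ distinct primes from each $\cP_j$. The {\it $j$-prefix} of $d\in\cD$ is the product of its prime factors in $\cP_0\cup\ldots\cup\cP_{j-1}$. Call an integer $v$ {\it typical} if no $p\in\cP$ divides it twice, and
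$$\omega_0(v)=u+1,\qquad|\omega_j(v)-s_j-\lambda_j|\leq\lambda_j/S\quad(1\leq j\leq J).$$
Such a $v$ has $D(v)=\prod_j\binom{\omega_j(v)}{s_j}$ divisors in $\cD$.

An {\it incidence} is a pair $(v,d)$ with $v$ typical, $d\in\cD$ and $d\mid v$. Let $(\mathbf v,\mathbf d)$ be a uniformly random incidence, with $v$ taken modulo $\prod_{p\in\cP}p^2$. Split $\cD$ into the classes $\cD_\iota=\{d:\lfloor\epsilon^{-1}\log d\rfloor=\iota\}$. Call $\iota$ {\it common} if $\P(\mathbf d\in\cD_\iota)\geq\epsilon^2/\ell$. For an incidence with $d\in\cD_\iota$ put
$$\psi(v,d)=\frac1{D(v)\,\P(\mathbf d\in\cD_\iota)}.$$
Let $\Psi_j(v,d)$ be the sum of $\psi(v,d')$ over the divisors $d'\in\cD_\iota$ of $v$ that have the same $j$-prefix as $d$. Call the incidence {\it crowded} if
$$\Psi_j(v,d)>\theta_j:=C_1e^{-6r_j}/u\quad\text{for some }1\leq j\leq J.$$

\begin{lemma}\label{lem:design}
One can choose $S,r,C_1$ in terms of $\cN,B,\epsilon$ alone so that the following hold for every $u$ and all large $J$.
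\begin{enumerate}[label=(\roman*)]
\item Every $d\in\cD$ is at most $e^{2\ell}$. A typical $v$ has $O_S(\log\ell)$ prime factors in $\cP$. Also $\min D\geq\ell^{B/4}$ and $\max D\leq\sqrt\ell\min D$.
\item We have $\kappa\gg_{r,u}1$. For $d\in\cD$, the integers $n$ with $dn$ typical satisfy $\omega_0(n)=u$, and have density at least $(1-\epsilon)\kappa$.
\item We have $\P(\mathbf d=d)\leq e^{-\ell_1}$ for every $d$. With probability $1-O(\epsilon)$, the class of $\mathbf d$ is common and $(\mathbf v,\mathbf d)$ is not crowded.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $j\geq1$, the $j$th factor of $D(v)$ is at least $(S/2)^{\lambda_j/2}$. This is at least $e^{Br_j}$ if $S$ is large. The factor changes by a ratio of at most $3S$ when $\omega_j(v)$ changes by $1$. Hence $\max D/\min D\leq(3S)^{4r_{J+1}/S}\leq\sqrt\ell$ for large $S$, and $D(v)\geq e^{Br_J}=\ell^{B/4}$. The other claims follow from $\sum_jr_j\ll\log\ell$, and from $\sum_{j\geq1}s_je^{-r_j}\leq1$ for large $r$.

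(ii) We have $\kappa\sim e^{-\lambda_0}\lambda_0^u/u!$ as $J\to\infty$. The integers that share a factor with $d$, or are divisible by the square of a prime in $\cP$, have density $o(1)$. The $\omega_j$ are independent. By Chebyshev's inequality, the conditions on $\omega_1,\ldots,\omega_J$ fail with probability at most $\sum_{j\geq1}S^2/\lambda_j$. This is at most $\epsilon/2$ for large $r$.

(iii) Given $\mathbf v$, let $\mathbf d'$ be an independent copy of $\mathbf d$. Condition on the numbers $\omega_i(\mathbf v)$, and list the prime factors of $\mathbf v$ from each $\cP_i$ in random order. Each list of distinct primes has probability proportional to $\prod1/p$. The divisors $\mathbf d,\mathbf d'$ correspond to independent uniformly random sets of positions. Given all other entries, an entry from $\cP_i$ equals $p$ with probability at most $1/p$. This proves the first claim.

The divisors $\mathbf d,\mathbf d'$ have the same $i$-prefix with probability at most $e^{-Br_{i-1}}/u$. Suppose they first differ in $\cP_i$. Then some entry from $\cP_i$ belongs to $\mathbf d$ but not to $\mathbf d'$. If the classes are to agree, its logarithm must lie in an interval of length $\epsilon$ determined by the other entries. This has probability $O(1/\ell_{i+1})$. So $\mathbf d,\mathbf d'$ have the same class and the same $j$-prefix with probability
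$$\ll\frac1u\sum_{i=j}^J\frac{e^{-Br_{i-1}}}{\ell_{i+1}}+\frac{e^{-Br_J}}u\ll_r\frac{e^{-8r_j}}{u\ell}.$$
Restricted to common classes, $\Psi_j(\mathbf v,\mathbf d)$ thus has expectation $O_r(\epsilon^{-2}e^{-8r_j}/u)$. By Markov's inequality, crowded incidences in common classes have probability at most $\epsilon$ once $C_1$ is large. There are at most $3\ell/\epsilon$ classes, so the uncommon ones have probability at most $3\epsilon$.
\end{proof}

\section{Establishing Proposition~\ref{prop:model}}\label{sec:proof}

It suffices to obtain an error $O(\epsilon)$, where implied constants may now depend on $k$ and $q$. Exponents written $O(1)$ depend only on $k$. We choose the parameters in the following order:
\begin{itemize}
\item $B$ large in terms of $k$, and then $S,r,C_1$ as in Lemma~\ref{lem:design};
\item $\epsilon_1=(\epsilon/C_1)^2$, $A=100/\epsilon_1^2$ and $u=\lceil A/\epsilon_1\rceil$;
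\item $J$ large in terms of all of these and the constants in \eqref{eq:range}.
\end{itemize}
Finally $x$ is large in terms of $J$. In this section $o(1)$ refers to $J\to\infty$.

\subsection{A random set}
Put $Q=q\prod_{p\in\cP}p^2$. Fix a common $\iota$ and an integer $0\leq y_0<Q$. Put $N=e^{\epsilon\iota}$, so that $N\leq d<e^{\epsilon}N$ for $d\in\cD_\iota$. Let $W$ be the least multiple of $Q$ with $W\geq2NH$. Let $V$ be the set of typical integers in $(y_0,y_0+W]$.

We call the elements $d\in\cD_\iota$ {\it edges}, and write $e_d=\{v\in V:d\mid v\}$. Then $\kappa H/2\leq|e_d|\leq3\kappa H$. Choose weights $\pi(v)$ proportional to $D(v)$, scaled so that $\max_{v,d}\pi(v)|e_d|=\ell^{-10}$. By Lemma~\ref{lem:design}(i),
\begin{equation}\label{eq:pi}
\ell^{-11}\leq\pi(v)|e_d|\leq\ell^{-10},\qquad\psi(v,d)\leq\ell^{2-B/4}.
\end{equation}
The total mass $m=\pi(V)$ is independent of $x$. We have $\sum_d\pi(e_d)\leq m\max D$, and $|\cD_\iota|\geq\epsilon^2e^{\ell_1}/\ell$ by Lemma~\ref{lem:design}(iii). Together with \eqref{eq:pi}, these give
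\begin{equation}\label{eq:m}
|\cD_\iota|\leq m\ell^{O_S(1)},\qquad e^{\sqrt\ell}\leq m\leq e^{2\ell}.
\end{equation}
Let $\E_d$ refer to the law of $\mathbf d$ conditioned on $\cD_\iota$. For any $F$,
\begin{equation}\label{eq:inc}
\E_d\E_{v\in e_d}F(v,d)=\frac1m\sum_{v\in V}\pi(v)\sum_{\substack{d\in\cD_\iota\\d\mid v}}\psi(v,d)F(v,d).
\end{equation}
For each $v$, the uncrowded incidences with a given $i$-prefix have total $\psi$-weight at most $\theta_i$. This also holds for $i=0$ with $\theta_0=2C_1$, since there are at most $u+1$ possible $1$-prefixes.

Let $\mathbf y$ be a uniformly random multiple of $Q$ in $[0,Nx)$. Form $\bX_0$ by keeping each $v\in V$ with $\mathbf y+v\in\cN$ independently with probability $\pi(v)/\beta$. This is at most $1$ by \eqref{eq:range} and \eqref{eq:pi}. Then
\begin{equation}\label{eq:corr}
\frac{\P(U\subseteq\bX_0)}{\pi^U}=\E\prod_{v\in U}f(\mathbf y+v).
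\end{equation}
Let $K\leq m^2$, and let $F\geq0$ be a function on $V^K$ that depends only on residues modulo $Q$. Lemma~\ref{lem:sieve} gives
\begin{equation}\label{eq:H}
\E\sum_{\substack{v_1,\ldots,v_K\in\bX_0\\\text{distinct}}}F(v_1,\ldots,v_K)\leq(CK)^{2K}\sum_{v_1,\ldots,v_K\in V}F(v_1,\ldots,v_K)\prod_i\pi(v_i),
\end{equation}
where $C$ depends only on $\cN$ and $q$.

Let $\bX=\bX_0$ if $|\bX_0|\leq m^2$ and $|\bX_0\cap e_d|\leq\ell^2$ for every edge. Otherwise let $\bX=\emptyset$. By \eqref{eq:H} with $K=1$ and $K=\lceil\ell^2\rceil$, we have $\P(\bX\neq\bX_0)\ll e^{-\sqrt\ell}$. By Cauchy--Schwarz, \eqref{eq:pi} and \eqref{eq:H}, replacing $\bX_0$ by $\bX$ therefore changes \eqref{eq:corr} by $o(1)$ on average over the $j$-tuples in any $e_d$, for $j\leq k$.

The mean square bound in Lemma~\ref{lem:sieve} gives \eqref{eq:L2}, because $m^K(CK)^{4K}\leq m^{10K}$ for $K\leq m^2$. Take $t$, $\bT$ and $\rho$ from Lemma~\ref{lem:pin}. By \eqref{eq:I1} and \eqref{eq:pi}, for every $Z$ and every edge,
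\begin{equation}\label{eq:M0}
\E_{v\in e_d}\rho(v|Z)\leq M_0:=\ell^{14}.
\end{equation}

\subsection{Conditional independence}
Call $\vec v=(v_1,\ldots,v_j)\in e_d^j$ {\it separated} if no two of the numbers $v_i/d$ share a prime of $\cP$. Any two entries of a separated tuple are distinct, and $d$ is the only edge dividing both. We write $\E^*$ for the average $\E_d\E_{\vec v\in e_d^j}\E$, with the non-separated terms replaced by $0$.

\begin{lemma}\label{lem:factor}
For $j\leq k$ we have $\E^*\big|\rho(\vec v\,|\bT)-\prod_i\rho(v_i|\bT)\big|=o(1)$.
\end{lemma}

\begin{proof}
Write $\bT_i=\bT+v_1+\ldots+v_i$. For $2\leq i\leq k$ consider the average over $i$-tuples
$$E_i=\E^*\rho(v_1,\ldots,v_{i-1}|\bT)\,\big|\rho(v_i|\bT_{i-1})-\rho(v_i|\bT_{i-2})\big|.$$
Let $E_i'$ be the same average with $\KL(\rho(v_i|\bT_{i-1}),\rho(v_i|\bT_{i-2}))$ in place of the absolute value. Cauchy--Schwarz and \eqref{eq:M0} give $E_i^2\leq4M_0^iE_i'$.

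By \eqref{eq:pi} and \eqref{eq:inc}, the weight of $(d,\vec v)$ in $E_i'$ is at most $\ell^{O(1)-B/4}m^{-1}\prod_l\pi(v_l)$. Apply \eqref{eq:I2} with $U=\{v_1,\ldots,v_{i-2}\}$, and sum over these variables. This costs a factor $\ell^{O(1)}$, because $|\bT\cap e_d|\leq\ell^2$. Each pair $(v_{i-1},v_i)$ occurs for at most one $d$. So what remains is bounded by \eqref{eq:pin2}, and $E_i'\leq\ell^{O(1)-B/4}$.

Now $\rho(\vec v\,|\bT)=\prod_i\rho(v_i|\bT_{i-1})$. By telescoping, the difference in the lemma is at most
$$\sum_{1\leq l<i\leq j}\rho(v_1,\ldots,v_{i-1}|\bT)\,\big|\rho(v_i|\bT_l)-\rho(v_i|\bT_{l-1})\big|\prod_{i'>i}\rho(v_{i'}|\bT).$$
Use \eqref{eq:M0} to average out $v_j,\ldots,v_{i+1}$ and then $v_{i-1},\ldots,v_{l+1}$. The $(l,i)$ term contributes at most $M_0^kE_{l+1}\leq\ell^{O(1)-B/8}$.
\end{proof}

\subsection{The sample predicts few prime factors}
Let $d$ be an edge, and let $p\in\cP$ with $p\nmid d$. Call the pair $(d,p)$ {\it predicted} if
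$$\E_{v\in e_d}1_{p\mid v}\,\rho(v|\bT)\geq\zeta:=M_0^{-k}\ell^{-2}.$$
The set $\mathcal L(\bT)$ of predicted pairs depends only on $\bT$. By \eqref{eq:m} and \eqref{eq:M0}, it has at most $m\ell^{O_S(1)}$ elements. Call an incidence $(v,d)$ {\it exposed} if $dp\mid v$ for some predicted pair $(d,p)$.

Put
$$\Lambda=\lceil\ell^{3/4}\rceil,\qquad\Lambda_i=\Big\lfloor\frac{\Lambda\ell_{i+1}}{A\ell}\Big\rfloor\geq1\quad(1\leq i\leq J).$$
Call a set of edges {\it spread} if, for each $i$, at most $\Lambda_i$ of its members share any one $i$-prefix. Call $v$ {\it heavy} if there is a spread set of $\Lambda$ edges $d$ with every $(v,d)$ exposed.

\begin{lemma}\label{lem:heavy}
The expected number of heavy points in $\bX\setminus\bT$ is $O(\epsilon_1m)$.
\end{lemma}

\begin{proof}
For a set $\cR$ of pairs $(d,p)$, define $\cC(\cR)\subseteq V$ as follows. A point $v$ belongs to it if there is a spread set of $\Lambda$ edges $d$, each having some $(d,p)\in\cR$ with $dp\mid v$. Let $\mathbf O$ be the set of pairs such that $dp$ divides a point of $\bX$. We first show that
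\begin{equation}\label{eq:container}
\P(v\in\cC(\mathbf O))\leq e^{-A\ell/2}\qquad(v\in V).
\end{equation}

Call $v'\in V$ a {\it relative} of $v$ if some $dp$ divides both; we allow $v'=v$. We give each relative a cost $c(v')$.
\begin{itemize}
\item Suppose $v,v'$ share $a+1\geq2$ primes of $\cP_0$. Put $c(v')=a\ell_1$. Their common edges have at most $a+1$ different $1$-prefixes.
\item Otherwise, let $i\geq1$ be least such that they share more than $s_i$ primes of $\cP_i$. Put $c(v')=\ell_{i+1}$. Their common edges all have the same $i$-prefix.
\end{itemize}
Since $2\ell_2\leq\ell_1$, in either case a spread set contains at most $\Lambda c(v')/(A\ell)$ common edges of $v$ and $v'$. So if $v\in\cC(\mathbf O)$, then $\bX$ contains a set of at most $\Lambda$ relatives of $v$ with total cost at least $A\ell$.

For each relative $v'$ there are an edge $d$ and a product $g$ of primes of $\cP$ such that $dg$ divides both $v$ and $v'$, and $g\geq e^{c(v')}\geq e^{\sqrt\ell}$. Given $v$, there are $\ell^{O_S(1)}$ choices of $(d,g)$. By \eqref{eq:pi}, the multiples of $dg$ have $\pi$-mass at most $1/g$. Hence
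$$\sigma:=\sum_{v'}\pi(v')e^{c(v')/2}\leq\ell^{O_S(1)}e^{-\sqrt\ell/2}.$$
By \eqref{eq:H}, the probability in \eqref{eq:container} is at most $e^{-A\ell/2}\sum_{1\leq K\leq\Lambda}(CK)^{2K}\sigma^K\leq e^{-A\ell/2}$, as claimed.

It follows that $\pi(\cC(\mathbf O))\leq me^{-A\ell/4}$, outside an event of probability at most $e^{-A\ell/4}$. Suppose this bound holds and $\bX\setminus\bT$ contains a set $X'$ of $n_1=\lceil\epsilon_1m\rceil$ heavy points. Collect $\Lambda$ witnessing pairs for each of them. We obtain $\cR\subseteq\mathcal L(\bT)\cap\mathbf O$ with
\begin{equation}\label{eq:witness}
|\cR|\leq\Lambda n_1,\qquad X'\subseteq\cC(\cR),\qquad\pi(\cC(\cR))\leq me^{-A\ell/4}.
\end{equation}

Let $\mathcal F$ be the family of all disjoint unions $T\cup X'\cup X''$ such that $|X'|=n_1$ and \eqref{eq:witness} holds for some $\cR\subseteq\mathcal L(T)$. This family is not random, and we have just seen that it contains $\bX$ on the event in question. Given $T$, the bound on $|\mathcal L(T)|$ shows that there are at most $\exp(O_S(\Lambda m\log\ell))\leq e^{m\ell}$ choices of $\cR$. Also $\sum_{Z\subseteq V}\pi^Z\leq e^m$. Therefore
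$$\sum_{Z\in\mathcal F}\pi^Z\leq e^{2m}e^{m\ell}\,\frac{(me^{-A\ell/4})^{n_1}}{n_1!}\leq\exp\Big(2m\ell-\frac{25m\ell}{\epsilon_1}\Big).$$
On the other hand, \eqref{eq:L2} and \eqref{eq:m} give
$$\sum_{|Z|\leq m/\epsilon_1}\frac{\P(\bX=Z)^2}{\pi^Z}\leq\exp\Big(\frac{21m\ell}{\epsilon_1}\Big).$$
By Cauchy--Schwarz, $\P(\bX\in\mathcal F,\ |\bX|\leq m/\epsilon_1)\leq e^{-m\ell}$.

Since $\E|\bX|^2\ll m^2$, the two rare events contribute $o(m)$ to the expectation in the lemma, and the event $|\bX|>m/\epsilon_1$ contributes $O(\epsilon_1m)$. Outside these events there are fewer than $n_1$ heavy points in $\bX\setminus\bT$.
\end{proof}

\begin{lemma}\label{lem:exposed}
For $j\leq k$ we have
$$\E^*\rho(\vec v\,|\bT)\,1_{(v_1,d)\text{ exposed and not crowded}}\ll\epsilon.$$
\end{lemma}

\begin{proof}
Put $\bY(v,d)=\sum\prod_{i=2}^j(\pi(v_i)|e_d|)^{-1}$, summed over $v_2,\ldots,v_j\in\bX\cap e_d$ with $(v,v_2,\ldots,v_j)$ separated. Thus $\bY\leq M_0^k$. By \eqref{eq:I1} and \eqref{eq:inc}, it suffices to bound
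\begin{equation}\label{eq:exp}
\frac1m\E\sum_{v\in\bX\setminus\bT}\ \sum_{\substack{d:\ (v,d)\text{ exposed}\\\text{and not crowded}}}\psi(v,d)\bY(v,d).
\end{equation}
For an $i$-prefix $\mathfrak p$, let $\bY_{\mathfrak p}(v)$ be the sum of $\psi(v,d)\bY(v,d)$ over all uncrowded incidences of $v$ with that prefix. For $0\leq i\leq J$ we claim that
\begin{equation}\label{eq:second}
\frac1m\E\sum_{v\in\bX}\sum_{\mathfrak p}\bY_{\mathfrak p}(v)^2\ll C_1\theta_i+\ell^{O(1)-B/4}.
\end{equation}
Expand the square as a sum over $d,d'$. If $d\neq d'$, separation forces the two tuples to meet only in $v$. So \eqref{eq:H}, with $K=2j-1$, bounds these terms by $O(\theta_0\theta_i)$. The terms with $d=d'$ are covered by \eqref{eq:pi}. This proves the claim.

By Cauchy--Schwarz, Lemma~\ref{lem:heavy} and the case $i=0$ of \eqref{eq:second}, the heavy points contribute $O(C_1\sqrt{\epsilon_1})=O(\epsilon)$ to \eqref{eq:exp}.

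Suppose $v$ is not heavy, and take a maximal spread set of its exposed edges. This set has fewer than $\Lambda$ members, whose total contribution to \eqref{eq:exp} is $\ell^{O(1)-B/4}$. Every other exposed edge has, for some $i$, an $i$-prefix that is already shared by $\Lambda_i$ members. There are at most $\Lambda/\Lambda_i\leq2Ae^{2r_i}$ such $i$-prefixes. By Cauchy--Schwarz and \eqref{eq:second}, they contribute
$$\ll\sum_{i=1}^J\big(Ae^{2r_i}\big)^{1/2}\big(C_1\theta_i+\ell^{O(1)-B/4}\big)^{1/2}\ll C_1\sqrt{A/u}+o(1)\ll\epsilon.\qedhere$$
\end{proof}

\subsection{Construction of the model}
Let $M_1$ be large in terms of $J$. For $v\in e_d$, put $\bg_d(v)=0$ if $(v,d)$ is crowded or exposed, or if $\rho(v|\bT)>M_1$. Otherwise put $\bg_d(v)=\rho(v|\bT)$. Let $c_\iota$ be the probability that $(\mathbf v,\mathbf d)$ is crowded, given $\mathbf d\in\cD_\iota$. We claim that, for $j\leq k$,
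\begin{equation}\label{eq:edge}
\E_d\E_{\vec v\in e_d^j}\Big|\E\prod_if(\mathbf y+v_i)-\E\prod_i\bg_d(v_i)\Big|\ll\epsilon+c_\iota.
\end{equation}
By \eqref{eq:corr} and \eqref{eq:I1}, it suffices to bound the average of $|\rho(\vec v\,|\bT)-\prod_i\bg_d(v_i)|$.

First take the non-separated tuples. They form a proportion $O(\ell^2e^{-\sqrt\ell})$ of $e_d^j$, so $\rho(\vec v\,|\bT)$ contributes $o(1)$ by \eqref{eq:H}. If $\bg_d(v_1)\neq0$, then $(d,p)$ is not predicted for any $p\in\cP$ dividing $v_1/d$. So $\prod_i\bg_d(v_i)$ contributes $O(M_0^{k-1}\ell\zeta)=o(1)$.

Next take the separated tuples. If no entry was set to zero, Lemma~\ref{lem:factor} applies. Otherwise the difference equals $\rho(\vec v\,|\bT)$, and by symmetry we may assume that $v_1$ was set to zero. Crowded incidences contribute $O(c_\iota)$ by \eqref{eq:H}. Uncrowded exposed incidences contribute $O(\epsilon)$ by Lemma~\ref{lem:exposed}. By \eqref{eq:M0}, \eqref{eq:inc} and \eqref{eq:pin1}, uncrowded incidences with $\rho(v_1|\bT)>M_1$ contribute $O(M_0^kC_1\ell/\log M_1)=O(\epsilon)$. This proves \eqref{eq:edge}.

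\begin{proof}[Proof of Proposition~\ref{prop:model}]
Draw $\mathbf d$ from its unconditioned law. Independently, draw $\mathbf y_0$ uniformly from $[0,Q)$, and put $\mathbf n_0=\lfloor\mathbf y_0/\mathbf d\rfloor$. Run the construction above for $\mathbf y_0$ and the class of $\mathbf d$, and set
$$\bg(h)=\kappa^{-1}\bg_{\mathbf d}(\mathbf d(\mathbf n_0+h))\qquad(h\in[H]).$$
We interpret this as $0$ if the class is uncommon or the argument is not typical. Then $\bg$ is bounded independently of $x$, and $\mathbf n_0$ is uniform modulo $q$.

Put $w_J(n)=\kappa^{-1}1_{\omega_0(n)=u}$. We claim that
\begin{equation}\label{eq:tilted}
\E_{h\in[H]^j}\Big|\E_{n\leq x}1_{n\equiv b\,(q)}\prod_i(w_Jf)(n+h_i)-\E\Big[1_{\mathbf n_0\equiv b\,(q)}\prod_i\bg(h_i)\Big]\Big|\ll\epsilon.
\end{equation}
Given $\mathbf d=d$, the integer $\mathbf n=\mathbf y/d+\mathbf n_0$ is uniform on an interval $[0,x')$ with $x'=(1+O(\epsilon))x$. It is congruent to $\mathbf n_0$ modulo $Q/d$. We make three changes to the first average in \eqref{eq:tilted}: we replace $n$ by $\mathbf n$, discard the uncommon classes, and discard the terms in which some $d(\mathbf n+h_i)$ is not typical. Each change costs $O(\epsilon)$, by Lemma~\ref{lem:design} and by Lemma~\ref{lem:sieve} applied to each choice of residues modulo $Q$.

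In the remaining terms put $v_i=d(\mathbf n_0+h_i)\in e_d$. Since $d\in\cN$ is coprime to $\mathbf n+h_i$, we have
$$(w_Jf)(\mathbf n+h_i)=\kappa^{-1}f(\mathbf y+v_i).$$
As $(\kappa H)^{-1}\leq3/|e_d|$, averaging \eqref{eq:edge} over $\iota$ and $y_0$ gives \eqref{eq:tilted}.

It remains to remove the weight $w_J$. Choose $J$ uniformly from $J_1$ consecutive large integers. The corresponding sets $\cP_0$ are disjoint. So the periodic functions $(n_1,\ldots,n_j)\mapsto\prod_iw_J(n_i)$ are independent, with mean $1$ and variance $O_{r,u}(1)$. If $J_1$ is large, their average is within $\epsilon$ of $1$ in mean. By Lemma~\ref{lem:sieve}, averaging \eqref{eq:tilted} over $J$ therefore removes $w_J$ at a cost $O(\epsilon)$. Finally, condition on $\mathbf n_0\equiv b\pmod q$.
\end{proof}

\appendix

\section{The upper bound sieve}

Put $\delta(x)=\prod_{p\leq x,\ p\text{ bad}}(1-1/p)$. Under (R1) we have $\beta(x)\asymp\delta(x)$; see the discussion after \cite[Definition 1.8]{MR}.

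\begin{proof}[Proof of Lemma~\ref{lem:sieve}]
Put $R=x^{1/20}$ and $z=x^{1/(50K)}$. For each bad prime $p\leq z$ with $p\nmid Q$, remove the classes $n\pmod{p^2}$ for which $p$ exactly divides some $n+h_i$. Let $g_p\leq K/p$ be their density. We may assume $g_p<1$.

Selberg's sieve leaves at most $|I|/(QG)+O(R^6)$ integers. Here $G$ is the sum of $\prod_{p\mid d}g_p/(1-g_p)$ over the squarefree $d\leq R$ composed of these primes. If these weights, summed over all such $d$, are normalised to be a probability measure, then $\log d$ has mean $\sum_pg_p\log p\leq\frac12\log R$. So Markov's inequality gives $G\geq\frac12\prod_p(1-g_p)^{-1}$.

Since $\delta(z)\ll K\beta$, the average in the lemma is at most
$$(CK)^K\prod_p(1-g_p)(1-1/p)^{-K}+o(1).$$
The primes $p\leq K^4$ contribute at most $(C\log2K)^K$. A larger prime contributes at most $1+3K/p$. If it divides no $h_i-h_j$, then $g_p=K(p-1)/p^2$, and it contributes at most $\exp(2K/p^2)$. This proves the first claim.

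By H\"older's inequality, the second claim follows if $\mathfrak s(h)^{K^2}$ has mean $O(1)$. Here $h$ runs over the non-zero terms of a progression of modulus $Q$ and length $Y\to\infty$, with $|h|\ll QY$. We have
$$\mathfrak s(h)^{K^2}\leq\sum_{d\mid h}\frac{(C_0K^3)^{\omega(d)}}d,$$
where $C_0$ is absolute, and $d$ is squarefree, coprime to $Q$ and free of primes up to $K^4$. Each $d\ll QY$ divides a proportion $1/d+O(1/Y)$ of the terms. So the mean is at most $\prod_{p>K^4}(1+C_0K^3/p^2)+o(1)\ll1$.
\end{proof}

\section{Short intervals and local densities}

We use the following qualitative form of \cite[Theorem 1.9 and Corollary 1.10]{MR}.

\begin{lemma}\label{lem:quoted}
Let $F=1_{\cN}\chi$, where $\chi$ is a fixed Dirichlet character. Suppose $X\to\infty$, $\delta(X)H\to\infty$ and $H\leq X^{1/17}$. If $F$ is real, then for all but $o(X)$ integers $y\in[X,2X]$,
$$\frac1H\sum_{y<n\leq y+H}F(n)=\frac1X\sum_{X<n\leq2X}F(n)+o(\delta(X)).$$
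If instead
\begin{equation}\label{eq:dist}
\min_{|t|\leq X}\sum_{p\leq X}\frac{|F(p)|-\operatorname{Re}F(p)p^{-it}}p\to\infty,
\end{equation}
then the left side is $o(\delta(X))$ for all but $o(X)$ such $y$.
\end{lemma}

Let $\mathcal X$ be the group of characters for which the series in (R2) converges. Up to finitely many exceptions, the good primes lie in the common kernel of any finite subgroup. So $|\mathcal X|\leq1/\alpha$ by (R1). Let $q_0$ be the least common multiple of the conductors.

\begin{proof}[Proof of Lemma~\ref{lem:MR}]
We may assume $q_0\mid q$. Let $\chi$ be a character modulo $q$.

Suppose $\chi$ is induced from $\mathcal X$. Then $F(n)=1_{\cN}(n)1_{(n,q)=1}$ is real. Applying Lemma~\ref{lem:quoted} to overlapping ranges shows that its long average changes by $o(\beta)$ when $X$ is multiplied by a bounded factor. The same argument for $1_{\cN}$ gives $\beta(tx)\sim\beta(x)$.

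For any other $\chi$ we verify \eqref{eq:dist}. Put $Y=\exp((\log X)^{3/4})$. If $|t|\leq1/\log Y$, the primes $p\leq Y$ contribute $\sum_{p\leq Y,\,p\in\cN}(1-\operatorname{Re}\chi(p))/p+O(1)$, which tends to infinity. Otherwise, the Vinogradov--Korobov zero-free region gives $\sum_{Y<p\leq X}p^{-1-ijt}\ll_j1$ for each fixed integer $j\neq0$. So $p^{it}$ equidistributes on the circle, with weights $1/p$ on $(Y,X]$. By (R1), good primes of total weight $\gg\log\log X$ then have $p^{it}$ bounded away from all values of $\chi$. This gives \eqref{eq:dist}.

Now write $n=n_1n_2$, where $n_1\mid q^\infty$ and $(n_2,q)=1$. The proportion of elements of $\cN\cap[1,x]$ with $n_1>T$ is $\ll\sum_{n_1>T}1/n_1+o(1)$, which is small for large $T$. For each fixed $n_1$, detect $n_2\bmod q$ by characters. We find that almost all intervals of length $H$ contain $(1+o(1))\beta H$ elements of $\cN$, with the following limiting distribution:
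\begin{itemize}
\item $n_1$ has law proportional to $1_{\cN}(n_1)/n_1$;
\item independently, $n_2\bmod q$ is uniform on the common kernel of $\mathcal X$.
\end{itemize}
This gives convergence in probability in the lemma. The normalised counts have bounded fourth moments by Lemma~\ref{lem:sieve}. So they converge in mean square, and the limits $\varpi_q(a)$ exist.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sing}]
For $p\nmid q_0$, let $\Omega_p$ be the union of the sets $p^j\Z_p^\times$ with $p^j\in\cN$. Let $\Omega_0\subseteq\prod_{p\mid q_0}\Z_p$ consist of the products $n_1g$, where $n_1\in\cN$ divides $q_0^\infty$ and $g$ is a unit in the common kernel of $\mathcal X$. By (R2), the limiting distribution just found is the product of the normalised Haar measures on these sets.

Hence $\fS_Q(h;b,q)$ is a product of local integrals, in which we group together the primes dividing $qq_0$. Each factor converges, uniformly in $h$, as $Q=w!\to\infty$. For $\cS$ we have $q_0=4$, and the local sets are the non-zero $p$-adic sums of two squares. So we recover the product in \cite{FKR}.

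Put $P(h)=\prod_{i<j}(h_i-h_j)$. For $p\nmid qq_0$, the complement of $\Omega_p$ lies in $p\Z_p$; let $x_p\leq1/p$ be its measure. If $p\mid Q$ and $p\nmid P(h)$, the local factor is $(1-kx_p)/(1-x_p)^k=1+O_k(1/p^2)$. In all cases it is $1+O_k(1/p)$. So $\fS(h;b,q)$ exists.

These estimates also show that, in both $\fS$ and $\fS_Q$, deleting the factors with $p>w_0$ changes the value by
$$\ll\Big(\frac1{w_0}+\sum_{\substack{p\mid P(h)\\p>w_0}}\frac1p\Big)\prod_{p\mid P(h)}\Big(1+\frac{O_k(1)}p\Big).$$
The product has bounded mean square, as in Appendix~A. As $H\to\infty$, the bracket has mean square $O_k(1/w_0)$. Letting $w\to\infty$ and then $w_0\to\infty$ proves the lemma.
\end{proof}

\end{document}
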